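\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Non-invariance of uniruledness]{Non-invariance of uniruledness and rational connectedness for families of compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the deformation invariance of uniruledness, due to Fujiki and Levine, and that of rational connectedness, due to Koll\'ar, Miyaoka and Mori, do not extend to general compact complex manifolds. In every dimension $n\geq 3$ a simply connected, rationally connected manifold specializes smoothly to a manifold without rational curves. In dimension $n\geq 5$ the loss need not be confined to special parameters: the non-uniruled fibers of a family over $\C$ can lie exactly over a prescribed convex polygon. If the total space has a pluriclosed metric, the exceptional parameters form a polar set.
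\end{abstract}

\maketitle

\section{Statement of results}

The following two theorems give smooth families of compact complex manifolds in which a moving family of rational curves disappears completely. A \emph{family} always means a proper holomorphic submersion $f:\cX\to T$ with connected base and connected fibers $X_t$.

\begin{Theorem}\label{rc}
For every $n\geq 3$ there is a family $f:\cX\to\C$ of simply connected $n$-dimensional manifolds with the following properties. The fibers $X_t$, $t\neq 0$, are mutually isomorphic, and every finite subset of $X_t$ lies on a rational curve. The fiber $X_0$ contains no rational curve.
\end{Theorem}

\begin{Theorem}\label{wall}
Let $\Pi\subset\C$ be the convex hull of a finite set with at least two elements. For every $n\geq 5$ there is a family $f:\cX\to\C$ of $n$-dimensional manifolds such that rational curves cover a nonempty open subset of $X_t$ if $t\notin\Pi$, while $X_t$ contains no rational curve if $t\in\Pi$.
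\end{Theorem}

Here a \emph{rational curve} is a nonconstant holomorphic map from $\PP^1$, or its image. A compact connected complex manifold $X$ is \emph{rationally connected} if two general points lie on a rational curve. There are three natural meanings of \emph{uniruled}:
\begin{itemize}
\item[(U1)] $X$ is covered by a compact family of curves whose general member is rational;
\item[(U2)] every point of $X$ lies on a rational curve;
\item[(U3)] rational curves cover a nonempty open subset of $X$.
\end{itemize}
Each implies the next, and they are equivalent if $X$ is bimeromorphic to a K\"ahler manifold.

Fujiki \cite[Prop.~2.3]{fu} and Levine \cite{le} proved in 1981 that uniruledness is a deformation invariant. Fujiki's form of the theorem assumes that, locally over $T$, the family is meromorphically dominated by a K\"ahler one. Koll\'ar, Miyaoka and Mori \cite{kmm} proved the invariance of rational connectedness in projective families. Recent work on these matters, such as \cite{hlr} and \cite[\S 2.2]{rw}, keeps hypotheses of this kind. As far as we know, it has remained open whether they can be removed. The answer is negative, whichever definition is used.

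\begin{Corollary}\label{cor}
In every dimension $n\geq 3$, none of the properties {\rm (U1)}, {\rm (U2)}, {\rm (U3)} and rational connectedness is closed under deformation. The set of parameters where {\rm (U3)} holds is always open, but for $n\geq5$ it can be nonempty without being dense. In particular its complement need not be a countable union of analytic subsets.
\end{Corollary}

The bound $n\geq 3$ is sharp (Remark 4.1). Section 2 collects the tools, and Section 3 proves the theorems along with the next proposition. It shows that (U3) cannot be replaced by (U2) for the family of Theorem \ref{wall}.

\begin{Proposition}\label{dense}
The family of Theorem \ref{wall} can be chosen so that, for $t\notin\Pi$, some nonempty open subset of $X_t$ meets no rational curve. Thus the rational curves of a compact complex manifold can cover an open set without being dense.
\end{Proposition}

\noindent{\bf Example.} Let $r\geq 2$ and $a\geq 0$. The bundle $E_t=\cO(a)^{\oplus r}$ on $\PP^1$ specializes to $E_0=\cO(-1)^{\oplus (r-1)}\oplus\cO(ra+r-1)$. Remove the zero sections and identify $v$ with $2v$. We obtain a family of dimension $r+1$ whose central fiber has no rational curve (Lemma \ref{jump}). For $a=0$ the other fibers are the product of $\PP^1$ with a Hopf manifold, so they satisfy (U1). For $a=1$ and $r=2$ they are the twistor space of $S^1\times S^3$. This example is elementary and may be known to experts, although we have no reference for it.

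\medskip
\noindent{\em Remark 1.1.} An isolated rational curve was known to be able to vanish in a non-K\"ahler limit. This happens to exceptional curves in Kato's degenerations of blown-up Hopf surfaces \cite{ka1}, and was analyzed by Dloussky and Teleman \cite{dt}. Those surfaces are not uniruled. For families of rational curves with a real boundary inside one fixed compact manifold, see Kato \cite{ka2} and Brunella \cite{br}. In our theorems \emph{all} rational curves, of every degree, have to be excluded from the fibers concerned.

\medskip
All the manifolds constructed here are non-K\"ahler. By way of contrast, Section 4 treats families with a K\"ahler or, more generally, a pluriclosed metric, where the behavior of Theorem \ref{wall} is impossible.

\section{Preliminaries}

A rational curve $h:\PP^1\to X$ is \emph{free} if $h^*T_X$ is globally generated. The first lemma is standard.

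\begin{Lemma}\label{free}
A compact complex manifold satisfies {\rm (U3)} if and only if it contains a free rational curve. Property {\rm (U3)} is open in any family.
\end{Lemma}

\begin{proof}
The space of rational curves $\PP^1\to X$ is a countable union of complex manifolds $S$. If $h$ is not free, then $h^*T_X$ has a negative summand, so its sections generate no fiber. Hence, if there is no free curve, no evaluation map $\PP^1\times S\to X$ has a regular point. By Sard's theorem the rational curves then cover a set of measure zero.

If $h$ is free in a fiber of a family $\cX$, then its graph has normal bundle $h^*T_X$, and $H^1(\PP^1,h^*T_X)=0$. By Kodaira's stability theorem \cite{ko}, the maps near $h$ into the fibers of $\cX$ form a manifold $S$, and the evaluation map $\PP^1\times S\to\cX$ is a submersion near $\PP^1\times\{h\}$. Both assertions follow.
\end{proof}

Next we recall the elliptic bundles of Calabi and Eckmann \cite{ce}. Let $L_1,L_2$ be line bundles on a complex manifold $B$, and let $P=L_1^\times\times_BL_2^\times$, where $L^\times$ is the complement of the zero section. The map $z\mapsto(e^z,e^{iz})$ embeds $\C$ as a closed subgroup of $(\C^*)^2$, and the quotient is an elliptic curve $A$. Thus
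\[ X(B;L_1,L_2):=P/\C \]
is a holomorphic principal $A$-bundle over $B$. The connecting map $\pi_2(B)\to\pi_1(A)=\Z^2$ is given, up to sign, by the degrees of $L_1$ and $L_2$.

\begin{Lemma}\label{lift}
Every rational curve in $X(B;L_1,L_2)$ projects to a rational curve $h$ in $B$ with
\begin{equation}\label{zero}
\deg h^*L_1=\deg h^*L_2=0 .
\end{equation}
Conversely, if $h$ satisfies \eqref{zero}, then its lifts cover the inverse image of $h(\PP^1)$.
\end{Lemma}

\begin{proof}
The projection is nonconstant because $A$ has no rational curve. The map $P\to P/\C$ is a principal $\C$-bundle and $H^1(\PP^1,\cO)=0$, so the curve lifts to $P$. This lift trivializes $h^*L_1$ and $h^*L_2$. Conversely, \eqref{zero} makes $h^*P$ trivial, and we take its constant sections.
\end{proof}

The next lemma uses Cox's homogeneous coordinates \cite{co1}, \cite{co2}.

\begin{Lemma}\label{toric}
Let $B$ be a smooth projective toric variety with invariant prime divisors $\Delta_1,\dots,\Delta_N$, and let $L_1,L_2$ be linearly independent in $\Pic B$. Suppose that a class $\beta\in H_2(B,\Z)$ satisfies
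\[ \beta\cdot L_1=\beta\cdot L_2=0,\qquad d_j:=\beta\cdot\Delta_j>0\quad(1\leq j\leq N). \]
Then every finite subset of $X=X(B;L_1,L_2)$ lies on a rational curve.
\end{Lemma}

\begin{proof}
By \cite{co1} there is a Zariski open set $U\subset\C^N$, with complement of codimension at least two, which is a principal bundle over $B$ with group $G=\Hom(\Pic B,\C^*)$. The group $G$ acts on the coordinate $y_j$ by the character $[\Delta_j]$. The bundle $P$ is associated with $U$ by the homomorphism $G\to(\C^*)^2$ that $L_1$ and $L_2$ define. This homomorphism is surjective by the independence assumption, and its kernel contains the one-parameter subgroup $\beta$. So there is a holomorphic surjection $\rho:U\to X$ which is invariant under $(y_j)\mapsto(\lambda^{d_j}y_j)$, $\lambda\in\C^*$.

Let $x_1,\dots,x_l$ be distinct points of $X$; we may assume $l\geq2$. Choose $y^{(i)}\in\rho^{-1}(x_i)$ and pairwise independent vectors $v_1,\dots,v_l\in\C^2$. Let $\mathcal A$ be the affine space of tuples $F=(F_1,\dots,F_N)$ of binary forms such that $F_j$ has degree $ld_j$ and $F(v_i)=y^{(i)}$ for all $i$. A form of degree at least $l$ takes arbitrary values at $l+1$ pairwise independent vectors. Hence, if $v$ is proportional to no $v_i$, evaluation at $v$ is a surjective affine map $\mathcal A\to\C^N$, and the condition $F(v)\notin U$ has codimension at least two in $\mathcal A$. This condition depends only on $[v]\in\PP^1$. A general $F\in\mathcal A$ therefore maps $\C^2\setminus 0$ into $U$. Then $\rho\circ F$ descends to a rational curve through all the $x_i$.
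\end{proof}

Finally, let $V=\C^2$ and $\PP(V)=\C\cup\{\infty\}$; projectivizations are always spaces of lines. Let $\Lambda=\R\cup\{\infty\}$, and let $H^+$ and $H^-$ be the upper and lower half planes. Fix a discrete, torsion-free, cocompact subgroup $\Gamma\subset SL(2,\R)$. For a holomorphic vector bundle $W$ of rank two on a complex manifold $M$, put
\[ Y=\PP(\Hom(W,V)),\qquad \Omega=Y\setminus\{[\varphi]:\ \operatorname{rank}\varphi=1,\ \im\varphi\in\Lambda\}. \]
The group $\Gamma$ acts on both by composition on the left. When $M$ is a point, $\Omega/\Gamma$ is one of Guillot's equivariant compactifications of quotients of $PSL(2,\C)$ \cite{gu}. We give a direct proof of the relative statement that we need.

\begin{Lemma}\label{guillot}
The action of $\Gamma$ on $\Omega$ is free and properly discontinuous, and $\Omega/\Gamma\to M$ is a proper submersion with connected fibers.
\end{Lemma}

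\begin{proof}
Give $W$ a Hermitian metric and $V$ the standard one. Let $\overline D$ be the closed disc of nonzero positive semidefinite real symmetric $2\times 2$ matrices modulo positive scalars. Its interior is $D=SL(2,\R)/SO(2)$. The map
\[ \mu:Y\to\overline D,\qquad [\varphi]\mapsto[\operatorname{Re}(\varphi\varphi^*)] \]
is continuous and $SL(2,\R)$-equivariant. For a real row vector $x$ we have $x\operatorname{Re}(\varphi\varphi^*)\,{}^t x=|x\varphi|^2$. So $\operatorname{Re}(\varphi\varphi^*)$ is degenerate exactly when $\im\varphi$ is a line belonging to $\Lambda$; that is, $\Omega=\mu^{-1}(D)$. It follows that $\Omega\to D\times M$ is proper and equivariant. Since $\Gamma$ acts freely, properly discontinuously and cocompactly on $D$, only the connectedness of the fibers remains. It holds because the set removed from each fiber $\PP^3$ of $Y$ is a submanifold $\PP^1\times\Lambda$ of real codimension three.
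\end{proof}

\section{Proof of main results}

We begin with the bundles of the Example. Let $r\geq 2$, $a\geq 0$ and $b=ra+r-1$, and let $x,y$ be homogeneous coordinates on $\PP^1$. The $r-1$ columns $x^{a+1}e_j+y^{a+1}e_{j+1}$, $1\leq j<r$, are everywhere independent. They define an exact sequence
\[ 0\to\cO(-1)^{\oplus(r-1)}\to\cO(a)^{\oplus r}\to\cO(b)\to 0 , \]
with extension class $\xi$, say. Let $\cE$ be the extension on $\PP^1\times\C$ with class $t\xi$, and let $E_t$ be its restriction over $t$. Then $E_0$ is the split extension. For $t\neq0$ there is an isomorphism $\cO(a)^{\oplus r}=E_1\to E_t$ which is multiplication by $t$ on the subbundle $\cO(-1)^{\oplus(r-1)}$.

\begin{Lemma}\label{jump}
Every holomorphic map from $\PP^1$ to the complement of the zero section in $E_0$ is constant. Consequently the central fiber in the Example has no rational curve.
\end{Lemma}

\begin{proof}
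Let $d$ be the degree of the composite with the projection to $\PP^1$. If $d=0$, the map has values in $\C^r\setminus 0$ and is constant. If $d>0$, it is a nowhere vanishing section of $\cO(-d)^{\oplus(r-1)}\oplus\cO(bd)$. This is impossible, since the first components vanish identically and the last has a zero. The second assertion follows because rational curves lift to unramified coverings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rc}]
Take $r=n-1$ and $a=1$. The first summand $\cO(-1)\subset\cE$, restricted over the points $0$ and $\infty$ of $\PP^1$, gives two disjoint sections of $\PP(\cE)\to\C$. Let $\cB$ be the blow-up of $\PP(\cE)$ along them, with exceptional divisors $D_1$ and $D_2$. Let $L_1$ be the pull-back of the tautological line subbundle of $\cE$, and let $L_2=\cO(D_1-D_2)$. Then
\[ \cX=X(\cB;L_1,L_2)\to\C \]
is a family of dimension $n$. The isomorphisms $E_1\to E_t$ preserve all these data, so the fibers with $t\neq0$ are mutually isomorphic.

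Each $B_t$ is simply connected. On a line in a general fiber of $B_t\to\PP^1$ the pair $(L_1,L_2)$ has degrees $(-1,0)$, and on a line in $D_2$ it has degrees $(0,1)$. So $\pi_2(B_t)\to\pi_1(A)$ is surjective, and $X_t$ is simply connected.

Suppose that a rational curve $h$ in $B_0$ satisfies \eqref{zero}. As $h^*L_1$ is trivial, the projection of $h$ to $\PP(E_0)$ lifts to the complement of the zero section in $E_0$. It is constant by Lemma \ref{jump}. Thus $h$ lies in $D_1$ or in $D_2$, and then $\deg h^*L_2\neq0$, a contradiction. By Lemma \ref{lift}, $X_0$ has no rational curve.

Now let $t\neq0$. Then $\PP(E_t)\cong\PP^1\times\PP^{r-1}$, and $L_1$ is the pull-back of $\cO(1,-1)$. In suitable coordinates the two centers are fixed by the standard torus, so $B_t$ is toric. Let $\beta$ be the class of degree $3$ on $\cO(1,0)$ and on $\cO(0,1)$, and of degree $1$ on $D_1$ and on $D_2$. Then $\beta\cdot L_1=\beta\cdot L_2=0$. An invariant prime divisor other than $D_1,D_2$ is the proper transform of a smooth member of $|\cO(1,0)|$ or $|\cO(0,1)|$. Its degree on $\beta$ is therefore at least $3-2=1$. Lemma \ref{toric} completes the proof.
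\end{proof}

We turn to Theorem \ref{wall}. Let $c_3,\dots,c_k$, $k\geq4$, be distinct points of $\C$ with convex hull $\Pi$, and put
\[ c_1=\infty,\quad c_2=t,\qquad \ve_1=\ve_2=+,\quad \ve_3=\dots=\ve_k=- . \]
We regard the $c_i$ also as lines in $V$. The rational curves of $X_t$ will be governed by the open set
\[ G_t=\{g\in PGL(V):\ g(c_i)\in H^{\ve_i}\ \text{for }1\leq i\leq k\}. \]

\begin{Lemma}\label{disc}
The set $G_t$ is nonempty if and only if $t\notin\Pi$.
\end{Lemma}

\begin{proof}
If $g\in G_t$, then $g^{-1}(H^-)$ is a round disc whose closure contains neither $\infty$ nor $t$. It is thus a Euclidean disc containing $c_3,\dots,c_k$, and hence $\Pi$. So $t\notin\Pi$. Conversely, if $t\notin\Pi$, some line strictly separates $t$ from $\Pi$, and a large open disc tangent to this line contains $\Pi$. Any M\"obius transformation carrying this disc onto $H^-$ belongs to $G_t$.
\end{proof}

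Choose distinct points $s_1,\dots,s_k\in\C\subset\PP^1$, and let $s$ be the coordinate on this $\PP^1$. On $M=\PP^1\times\C$ let $W$ be the sheaf of $V$-valued holomorphic functions whose restriction to $\{s_i\}\times\C$ takes values in $c_i$ for every $i$. Let $\iota:W\to V\otimes\cO$ be the inclusion. If $e_1(t),e_2(t)$ is a local holomorphic frame of $V$ with $e_1$ spanning $c_i$, then near $s=s_i$
\begin{equation}\label{frame}
e_1,\quad (s-s_i)e_2
\end{equation}
is a frame of $W$. So $W$ is a vector bundle of rank two. The bundle map $\iota$ is invertible where $s\neq s_1,\dots,s_k$, and it has rank one and image $c_i$ where $s=s_i$.

Form $Y$ and $\Omega$ as in Lemma \ref{guillot}, and define
\[ \ell_i=\{[\varphi]\in Y:\ s=s_i,\ \varphi(\ker\iota)=0\}. \]
The map $[\varphi]\mapsto(\im\varphi,t)$ identifies $\ell_i$ with $\PP(V)\times\C$. The circle $\Lambda$ is missing from $\Omega$, so $\ell_i\cap\Omega$ has two components:
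\[ Z_i=H^{\ve_i}\times\C,\qquad Z_i'=H^{-\ve_i}\times\C . \]
Both are closed $\Gamma$-invariant submanifolds of $\Omega$. We blow up the $Z_i$ but \emph{not} the $Z_i'$. Let $\widetilde\cB\to\Omega$ be this blow-up, with exceptional divisors $D_1,\dots,D_k$. On $\widetilde\cB$ consider the line bundles
\[ L_1=\cO_Y(1),\qquad L_2=L_1\otimes\cO_{\PP^1}(k)\otimes\cO(-D_1-\dots-D_k), \]
where pull-backs are understood. They descend to $\cB=\widetilde\cB/\Gamma$, since $\Gamma$ acts linearly on $V$. The centers $Z_i$ are smooth over $\C$. By Lemma \ref{guillot}, $\cB\to\C$ is therefore a family of compact fourfolds.

\begin{Lemma}\label{key}
For $g\in G_t$ the section $s\mapsto[g\iota(s)]$ of $Y_t\to\PP^1$ lies in $\Omega_t$, and its proper transform $h_g$ in $\widetilde B_t$ satisfies \eqref{zero}. Conversely, every rational curve in $\widetilde B_t$ which satisfies \eqref{zero} has the same image as some $h_g$ with $g\in G_t$.
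\end{Lemma}

\begin{proof}
View $q=\prod_i(s-s_i)$ as a section of $\cO_{\PP^1}(k)$, and view $\varphi$ as the tautological section of $\Hom(W,V)\otimes\cO_Y(1)$. Then
\[ \psi=q\,\varphi\,\iota^{-1} \]
is a holomorphic section of $\End(V)\otimes\cO_Y(1)\otimes\cO_{\PP^1}(k)$, with no zero where $q\neq0$. Let $\varphi_1,\varphi_2$ be the values of $\varphi$ on the frame \eqref{frame}. Up to a unit we have
\[ \psi(e_1)=(s-s_i)\varphi_1,\qquad\psi(e_2)=\varphi_2 . \]
Now $\ell_i=\{s=s_i,\ \varphi_2=0\}$, and $\varphi_1\neq0$ on $\ell_i$. So the entries of $\psi$ generate the ideal of $\bigcup_i\ell_i$. Dividing by the canonical section of $\sum D_i$, we get a section $\widetilde\psi$ of $\End(V)\otimes L_2$ on $\widetilde\cB$ whose zero set is exactly $\bigcup_iZ_i'$.

Let $g\in G_t$, represented by a matrix. The homomorphism $g\iota(s)$ has rank two where $q\neq 0$, and $[g\iota(s_i)]$ is the point $g(c_i)$ of $Z_i$. So the section lies in $\Omega_t$ and avoids every $Z_i'$. As $g\iota$ is nowhere zero, it trivializes $h_g^*L_1$. Along the section we have $\psi=qg$, so $h_g$ meets each $D_i$ with multiplicity one. Hence $\deg h_g^*L_2=k-k=0$.

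Conversely, let $h$ be a rational curve in $\widetilde B_t$ satisfying \eqref{zero}. Let $\bar h$ and $u$ be its projections to $\Omega_t$ and to $\PP^1$. Suppose that $u$ is constant. Then $\bar h$ maps into a fiber $\PP^3$ with degree $\deg h^*L_1=0$, so it is constant too. Thus $h$ lies in a fiber $\PP^2$ of some $D_i$, on which $L_2$ is $\cO(1)$. This contradicts \eqref{zero}. Therefore $u$ is surjective.

In particular $h$ is not contained in $\bigcup Z_i'$, so $h^*\widetilde\psi$ is not identically zero. Since $h^*L_2$ is trivial, $h^*\widetilde\psi$ is a constant matrix $g\neq0$. This has two consequences: the curve $h$ avoids every $Z_i'$, and
\begin{equation}\label{const}
\bar h(x)=[g\,\iota(u(x))]\qquad\text{whenever } u(x)\neq s_1,\dots,s_k .
\end{equation}

Let $i$ be an index such that $g$ does not annihilate the line $c_i$, and choose $x$ with $u(x)=s_i$. Then $g\iota(s_i)\neq0$, so \eqref{const} holds at $x$ by continuity. Hence $\bar h(x)$ is the point $g(c_i)$ of $\ell_i$. It lies in $\Omega$ and not in $Z_i'$, and we conclude that
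\begin{equation}\label{sign}
g(c_i)\in H^{\ve_i}.
\end{equation}
Suppose that $g$ has rank one. Since $c_1\neq c_2$ and $c_3\neq c_4$, relation \eqref{sign} applies to some $i\in\{1,2\}$ and to some $i\in\{3,4\}$. It gives $\im g\in H^+\cap H^-$, which is absurd. So $g$ is invertible, and \eqref{sign} holds for all $i$. Thus $g\in G_t$, and $h=h_g\circ u$ by \eqref{const}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wall} and Proposition \ref{dense}]
It is enough to treat $n=5$, since we may take the product with a complex torus. Put $\cX=X(\cB;L_1,L_2)$. Every rational curve in $B_t$ lifts to the covering $\widetilde B_t$. By Lemmas \ref{lift} and \ref{key}, the union of all rational curves in $X_t$ is therefore the inverse image of the union of the images in $B_t$ of the curves $h_g$, $g\in G_t$.

If $t\in\Pi$, this union is empty by Lemma \ref{disc}. Let $t\notin\Pi$. The map $(s,g)\mapsto[g\iota(s)]$ identifies
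\[ (\PP^1\setminus\{s_1,\dots,s_k\})\times PGL(V) \]
with an open subset of $\widetilde B_t$, on which $\Gamma$ acts by left multiplication of $g$. The curves $h_g$ fill exactly the part of this subset where $g\in G_t$, and this part is open and nonempty. They miss the nonempty $\Gamma$-invariant open part where $g(\infty)\in H^-$. Both assertions follow.
\end{proof}

Corollary \ref{cor} now follows. Its first assertion comes from Theorem \ref{rc} and, for (U1), from the Example with $a=0$. The rest comes from Lemma \ref{free} and Theorem \ref{wall}, applied to a triangle $\Pi$.

\medskip
\noindent{\em Remark 3.1.} 1) As $t$ approaches $0$ in Theorem \ref{rc}, or $\partial\Pi$ in Theorem \ref{wall}, the least area of a rational curve in $X_t$ tends to infinity, for any Hermitian metric on $\cX$. Otherwise Gromov's compactness theorem \cite{gr} would produce a rational curve in the limit fiber.

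2) We do not know whether a family can have rationally connected fibers over one nonempty open set and fibers without rational curves over another.

\section{K\"ahler and pluriclosed cases}

The area of a curve is a topological quantity for a K\"ahler metric. For a pluriclosed metric it varies pluriharmonically, a fact exploited by Ivashkovich \cite{iv} in his extension theorems. We adapt this idea to our question. The last assertion below is the known K\"ahler case of \cite{fu} and \cite{le}.

\begin{Proposition}\label{skt}
Let $f:\cX\to T$ be a family over a Riemann surface, with at least one fiber satisfying {\rm (U3)}. Suppose that $\cX$ carries a Hermitian form $\omega$ with $dd^c\omega=0$. Then there is a closed polar set $N\subset T$ such that, for $t\notin N$, rational curves cover $X_t$ outside a closed pluripolar set. If $d\omega=0$, every fiber satisfies {\rm (U2)}.
\end{Proposition}

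We use the following facts on the Barlet space of compact one-dimensional cycles in the fibers of $\PP^1\times\cX\to T$ (see \cite{bm}). It is a reduced complex space. The area is continuous on it, and the reduced irreducible cycles form a Zariski open subset. The cycles of bounded area supported in a given compact set form a relatively compact subset. We also use the Stein factorization in the following form \cite{ca}.

\begin{Lemma}\label{stein}
Let $e:Z\to\cX$ be a holomorphic map from a connected complex manifold, and suppose that all connected components of its fibers are compact. Then $e=e'\circ p$, where $p:Z\to Z'$ is a proper surjection with connected fibers onto a normal complex space, and $e'$ has discrete fibers.
\end{Lemma}

\begin{proof}[Proof of Proposition \ref{skt}]
Take a free rational curve in some fiber. Let $C$ be an irreducible component of the Barlet space which contains the graphs of all its small deformations in the fibers. The cycles in $C$ have degree one over $\PP^1$. So the reduced irreducible ones are graphs, and they form a connected dense subset of $C$. A map $\PP^1\to\cX$ with image in a coordinate chart is constant. It follows that all these graphs are graphs of nonconstant maps, and that no cycle in $C$ projects to a point of $\cX$. By Gromov's compactness theorem, every cycle in $C$ projects onto a connected union of rational curves.

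Let $Z$ be a resolution of the universal family over $C$. It is connected, and the evaluation map $e:Z\to\cX$ is somewhere a submersion, by the proof of Lemma \ref{free}. Let $v:Z\to\R$ be the area of the underlying cycle for the sum of $\omega$ and a Fubini--Study form. On the graph of $h$ it equals $\int_{\PP^1}h^*\omega$ plus a constant. Integration along the fibers commutes with $dd^c$, so $v$ is pluriharmonic outside a proper analytic subset. Being continuous, it is pluriharmonic on $Z$. Moreover $v>0$, and $(e,v):Z\to\cX\times\R$ is proper.

On each irreducible component of a fiber of $e$, the function $v$ attains its minimum and so is constant. Hence the connected components of the fibers are compact, and Lemma \ref{stein} applies. The function $v$ descends to a continuous function on $Z'$, which is pluriharmonic outside a proper analytic subset. Since $\dim Z'=\dim\cX$, the map $e'$ is locally a finite branched covering. Define
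\[ m(x)=\min\{v(z):\ e'(z)=x\}\in(0,+\infty] , \]
with $m(x)=+\infty$ if $x$ is not in the image.

Near a point where $m$ is finite, properness shows that $-m$ is the maximum of $-v$ over the sheets of finitely many finite branched coverings. There it is continuous, and plurisubharmonic outside an analytic subset, hence plurisubharmonic. At any other point $m$ tends to $+\infty$, again by properness. So $-m$ is plurisubharmonic on $\cX$, and it is not identically $-\infty$.

Let $N$ be the set of $t$ such that $m\equiv+\infty$ on $X_t$. It is closed, since $\{m<\infty\}$ is open. As $m$ is finite almost everywhere, near each point of $T$ there is a local section $\sigma$ of $f$ such that $-m\circ\sigma$ is subharmonic and not identically $-\infty$. This function equals $-\infty$ on $N$, so $N$ is polar. For $t\notin N$ the set $X_t\cap\{m=\infty\}$ is closed and pluripolar in $X_t$, and every other point of $X_t$ lies on a rational curve.

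If $d\omega=0$, then $v$ is constant. In that case $e$ is proper, and therefore surjective.
\end{proof}

\noindent{\em Remark 4.1.} 1) The set $\Pi$ is not polar. So the total space in Theorem \ref{wall} admits no pluriclosed metric.

2) In dimension at most two no metric assumption is needed. This is clear for curves. If a surface contains a free rational curve with image $R$, then $K\cdot R\leq-2$. By adjunction, either $R^2>0$, or $R$ is smooth with $R^2=0$. In both cases the surface is projective and birationally ruled \cite[IV.6, V.4]{bhpv}. The birationally ruled surfaces are those with Kodaira dimension $-\infty$ and even $b_1$, and such a surface is rationally connected exactly when $b_1=0$. These conditions are deformation invariant \cite{ii}. Thus Theorem \ref{rc} starts in the least possible dimension.

\end{document}
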